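\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\FL}{\mathbf{L}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\IP}{(\mathbf{I}-\mathbf{P})}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\odd}{\mathrm{odd}}
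\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Hilbert expansion in general domains]{Hilbert expansion of the Boltzmann equation with specular boundary condition in general smooth domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the compressible Euler limit of the cutoff Boltzmann equation, for soft and hard potentials, with specular reflection in smooth three-dimensional domains. No convexity or symmetry is assumed. The Hilbert expansion holds as long as the Euler solution is smooth, however much its temperature varies. The initial remainder may have a polynomial velocity tail. Its $L^\infty$ norm may be a small constant, provided the relative entropy is a small multiple of the cube of the Knudsen number. The proof uses the relative entropy with respect to a non-Maxwellian approximate solution, together with a parity property which delays the Knudsen layer until second order in the Knudsen number.
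\end{abstract}

\keywords{Boltzmann equation, compressible Euler equations, Hilbert expansion, specular reflection, curved boundary, relative entropy}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and Main Results}

\subsection{Introduction}
Gas dynamics is formally obtained from the Boltzmann equation through the series of Hilbert and of Chapman--Enskog in the Knudsen number $\mathscr K_n$. In the absence of walls, convergence to smooth compressible Euler flows was proved by Nishida \cite{Ni} for analytic data, and by Caflisch \cite{Caf} with a truncated Hilbert series. Guo, Jang and Jiang \cite{GJJ} later estimated the remainder by an $L^2$--$L^\infty$ method. That method requires the Euler temperature $T_0$ to satisfy
\begin{equation}\label{temp}
T_M<\inf T_0\le \sup T_0<2T_M\quad\text{for some constant }T_M.
\end{equation}

Near a wall the series has to be corrected by a viscous layer and a Knudsen layer \cite{Sone}. For specular reflection in the half-space, the corrected expansion was justified by Guo, Huang and Wang \cite{GHW} for hard spheres, and by Ouyang and Wang \cite{OW} for soft potentials. Other reflection laws on a flat wall are treated in \cite{JLT1,JLT2,JLW}. Less is known for curved walls. Huang, Ouyang and Wang \cite{HOW} proved the limit with specular reflection in a two-dimensional disk, using a Knudsen layer with geometric correction. Duan and Liu \cite{DL} treated general bounded domains with diffuse reflection, for fluid data within $O(\mathscr K_n)$ of a constant state. We know of no earlier proof of the compressible Euler limit with specular reflection in a general three-dimensional domain.

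The main theorem of \cite{OW} assumes a flat wall and \eqref{temp}. It also assumes that the initial remainder has a Gaussian tail and is $O(\mathscr K_n^{5/2})$ in $L^2$ and $O(\mathscr K_n)$ in $L^\infty$. In this paper we allow an arbitrary smooth compact wall, remove \eqref{temp}, admit polynomial tails, and replace the two sizes by $\delta_0\mathscr K_n^{3/2}$ and $\delta_0$. The accuracy of the expansion is the same as in \cite{OW}.

\smallskip

Put $\ve=\sqrt{\mathscr K_n}$ and $\cD=\pa_t+v\cdot\nabla_x$. We study
\begin{equation}\label{BE}
\cD F=\ve^{-2}Q(F,F),\qquad (x,v)\in\Omega\times\R^3,
\end{equation}
where $Q=Q_+-Q_-$ and
\[
Q_+(F_1,F_2)=\iint B\,F_1(v_*')F_2(v')\,d\omega dv_*,\qquad
Q_-(F_1,F_2)=\iint B\,F_1(v_*)F_2(v)\,d\omega dv_*,
\]
with $v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v+v_*-v'$. With $\cos\theta=(v-v_*)\cdot\omega/|v-v_*|$, the kernel is
\[
B=|v-v_*|^\kappa\beta(\theta),\quad -3<\kappa\le1,\quad
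0\le\beta\le\beta_0|\cos\theta|,\quad \bar\beta:=\int_{\mathbb S^2}\beta\,d\omega>0.
\]
Without loss of generality $B$ is even in $\omega$.

The domain $\Omega$ is \emph{either the half-space, or a connected open subset of $\R^j\times\mathbb T^{3-j}$, $0\le j\le3$, with compact (possibly empty) $C^\infty$ boundary}. This includes all smooth bounded and exterior domains of $\R^3$, and periodic cylinders over smooth bounded planar domains such as the disk. Let $d(x)$ be the signed distance to $\pa\Omega$, positive in $\Omega$. Let $e=\nabla d$, and let $z(x)$ be the nearest boundary point. These functions are smooth on a strip $|d|\le 2d_0$. The boundary condition is
\begin{equation}\label{BC}
F(t,x,v)=F\big(t,x,v-2(v\cdot e)e\big),\qquad x\in\pa\Omega.
\end{equation}
For almost every $(x,v)$ the billiard trajectory $\Phi_t(x,v)$ exists for all time and has locally finitely many reflections, all transversal. The flow $\Phi_t$ preserves $|v|$ and Lebesgue measure \cite[Chapter 6]{CFS}. A \emph{solution} of \eqref{BE}--\eqref{BC} means a mild solution: along almost every trajectory, $F$ is absolutely continuous with derivative $\ve^{-2}Q(F,F)$.

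\subsection{Asymptotic expansion}
Let $\sM(V)=(2\pi)^{-3/2}\exp(-|V|^2/2)$. For a fluid state $U=(p,u,T)$ set
\[
\rho=\frac pT,\qquad V=\frac{v-u}{\sqrt T},\qquad M_U=\rho T^{-3/2}\sM(V),\qquad \varsigma=\rho T^{\kappa/2}.
\]
For functions of $V$ define
\[
\Gamma(f,g)=\sM^{-1}Q(\sM f,\sM g),\quad \FL f=-\Gamma(1,f)-\Gamma(f,1),\quad (f,g)=\int f\,\overline g\,\sM\,dV .
\]
Then $Q(M_Uf,M_Ug)=\varsigma M_U\Gamma(f,g)$. The null space of $\FL$ is $\cN=\mathrm{span}\{1,V_1,V_2,V_3,|V|^2\}$, and $\FP$ is the orthogonal projection onto it.

\subsubsection{Interior expansion}
For a smooth field $U(t,x)$ and $f=f(t,x,V)$, write $\cD_Uf=M_U^{-1}\cD(M_Uf)$. We use the Chapman--Enskog coefficients $g_0=1$ and
\begin{equation}\label{CE}
g_j=\FL^{-1}\Big\{-\varsigma^{-1}\IP\cD_Ug_{j-1}+\sum_{i=1}^{j-1}\Gamma(g_i,g_{j-i})\Big\},\qquad g=\sum_{j=1}^5\ve^{2j}g_j .
\end{equation}
Time derivatives of $U$ are not eliminated. Let
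\[
\Pi=\int(v-u)\otimes(v-u)M_Ug\,dv,\qquad q=\frac12\int(v-u)|v-u|^2M_Ug\,dv,
\]
and $D_t=\pa_t+u\cdot\nabla$. The conservation laws for $M_U(1+g)$ are equivalent to $\cE[U]=0$, where $\cE$ has the components
\begin{equation}\label{fluid}
\begin{aligned}
\cE_p&=p^{-1}D_tp-T^{-1}D_tT+\dv u,\\
\cE_u&=\rho D_tu+\nabla p+\dv\Pi,\\
\cE_T&=\tfrac52\rho D_tT-D_tp+\Pi:\nabla u+\dv q.
\end{aligned}
\end{equation}
For $\ve=0$ this is the compressible Euler system of a monatomic gas. We fix any solution $U_0=(p_0,u_0,T_0)$ of that system with
\begin{equation}\label{euler}
U_0-(1,0,1)\in H^\infty((0,\tau)\times\Omega),\quad \inf p_0>0,\quad\inf T_0>0,\quad u_0\cdot e|_{\pa\Omega}=0,
\end{equation}
where $H^\infty=\bigcap_sH^s$ and $\tau<\infty$. We put $\mu=M_{U_0}$.

\subsubsection{Viscous boundary layer expansion}
Condition \eqref{BC} forbids any flux of mass, tangential momentum or energy through the wall:
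\begin{equation}\label{flux}
u\cdot e=0,\qquad (\Pi e)^\parallel=0,\qquad q\cdot e=0\qquad\text{on }\pa\Omega .
\end{equation}
Here vectors are decomposed as $u=u^\parallel+u^\perp e$. Let $\cS$ be the space of functions $\bar f(t,z,y)$ on $(0,\tau)\times\pa\Omega\times\R_+$ with $y^l\bar f\in H^\infty$ for all $l\in\mathbb N_0$. Fix a smooth function $\Upsilon\ge0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and write
\[
[\bar f](t,x)=\Upsilon(d/d_0)\,\bar f\big(t,z(x),d/\ve\big).
\]
We solve \eqref{fluid} and \eqref{flux} approximately by
\begin{equation}\label{Ueps}
U^\ve=U_0+\sum_{i=1}^5\ve^i\big(U_i+[\bar U_i]\big),\qquad U_i\in H^\infty,\quad \bar U_i\in\cS .
\end{equation}
The profiles $U_i,\bar U_i$ are called \emph{admissible} if they solve the linear problems \eqref{P1}--\eqref{P3}, which come from comparing powers of $\ve$. Their initial values are otherwise free.

\subsubsection{Knudsen boundary layer expansion}
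For $U=U^\ve$, the function $M_U(1+g)$ satisfies \eqref{BC} up to $O(\ve^4)$. This error is removed by a layer $\hat g$ of amplitude $\ve^4$ and thickness $\ve^2$, defined in \eqref{ghat}. Let $\Xi$ be smooth with bounded derivative, $\Xi(s)=s$ for $|s|\le\frac14$, and $|\Xi(s)|\le\min\{|s|,\frac12\}$. The approximate solution is the positive function
\begin{equation}\label{Fa}
F_a=M_{U^\ve}\big(1+\Xi(g+\hat g)\big).
\end{equation}

\subsection{Hilbert expansion}
We use weights $w(v)=\jb v^{\fk}\exp(\fa|v|^2)$ with
\begin{equation}\label{weight}
\fa=0,\ \ \fk\ge\fk_0,\qquad\text{or}\qquad 0<\fa<\frac1{2\sup T_0},\ \ \fk\ge0 .
\end{equation}
The number $\fk_0$, given in \eqref{k0}, depends only on $B$. We shall see that $F_a$ is a truncated Hilbert expansion:
\begin{equation}\label{hilb}
F_a=\mu+\sum_{i=1}^4\ve^i\big(F_i+[\bar F_i]\big)+\ve^5F_r^\ve,\qquad
\|wF^\ve_r(t)\|_{L^2}+\ve\|wF^\ve_r(t)\|_{L^\infty}\le C .
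\end{equation}
The interior terms $F_i(t,x,v)$ and the viscous layers $\bar F_i(t,z,y,v)$ do not depend on $\ve$. The Knudsen layer is contained in $F^\ve_r$. Define the relative entropy
\[
H(F|F_a)=\iint_{\Omega\times\R^3}\sh\,dvdx,\qquad \sh=F\log\frac F{F_a}-F+F_a\ge0,
\]
and measure the remainder of a solution $F^\ve$ by
\[
\mathcal Z(t)=H\big(F^\ve(t)|F_a(t)\big)^{1/2}+\ve^3\big\|w(F^\ve-F_a)(t)\big\|_{L^\infty}.
\]

\begin{theorem}\label{main}
Let $-3<\kappa\le1$, let $\Omega$ be as above, let $U_0$ be an Euler solution satisfying \eqref{euler}, and let $w$ satisfy \eqref{weight}. Then admissible profiles exist. For each choice of them there are $\ve_0,\delta_0,\delta_1,C>0$ such that, for $0<\ve\le\ve_0$, \eqref{hilb} holds and the following is true. If $F^\ve(0)\ge0$ and
\begin{equation}\label{data}
\mathcal Z(0)\le\delta_0\ve^3,
\end{equation}
then \eqref{BE}--\eqref{BC} has a solution $F^\ve\ge0$ on $[0,\tau]$, and
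\begin{equation}\label{est}
\sup_{0\le t\le\tau}\Big\{\mathcal Z(t)+\big\|w^{1/2}(F^\ve-F_a)(t)\big\|_{L^2}\Big\}\le C\big(\mathcal Z(0)+\ve^5\big).
\end{equation}
It is the only nonnegative solution with these data and with $\sup_t\|w(F^\ve-F_a)\|_{L^\infty}\le\delta_1$.
\end{theorem}

The norm $\|(F^\ve-F_a)/\sqrt\mu\|_{L^2}$ used in \cite{GHW,OW} is in general infinite for the data allowed here. Under the hypotheses made in \cite{OW}, we recover the estimate of that paper, with the same norms and powers, in every domain $\Omega$.

\begin{corollary}\label{cor}
Assume in addition \eqref{temp}, and take $\fa=1/(4T_M)$, $\fk\ge0$. Write $F^\ve=F_a+\ve^5F_R^\ve$. If $F^\ve(0)\ge0$ and
\[
\|F^\ve_R/\sqrt\mu\|_{L^2}+\ve^3\|wF_R^\ve\|_{L^\infty}
\]
is bounded uniformly in $\ve$ at $t=0$, then for small $\ve$ it is bounded uniformly in $\ve$ on $[0,\tau]$.
\end{corollary}

\begin{remark}
One may take $U_1=0$. If also $\mathcal Z(0)=O(\ve^5)$, for instance if $F^\ve(0)=F_a(0)$, then $F^\ve=\mu+\ve[\bar F_1]+O(\ve^2)$ in both norms below. Hence
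\[
\sup_t\|w^{1/2}(F^\ve-\mu)\|_{L^2}\le C\mathscr K_n^{3/4},\qquad
\sup_t\|w(F^\ve-\mu)\|_{L^\infty}\le C\mathscr K_n^{1/2}.
\]
Both rates are exact when $\bar U_1\ne0$. By \eqref{b1}, this happens unless $e\cdot\nabla T_0$ and $((\nabla u_0+\nabla u_0^t)e)^\parallel$ vanish identically on the wall.
\end{remark}

\begin{remark}
Condition \eqref{data} allows $F^\ve(0)=F_a(0)+\delta\,\Upsilon(|x-x_0|/\ve^2)\jb v^{-\fk_0}$ with a small $\delta>0$ independent of $\ve$. The data must still be close to $F_a(0)$ in entropy, and we do not construct initial layers.
\end{remark}

We now describe the main points of the proof and their origin.

The first is the remainder estimate. In $L^2(\mu^{-1})$, the quadratic term carries the factor $\ve^{-2}$ and transport produces a cubic velocity weight. Both difficulties disappear when one differentiates $H(F|F_a)$. The nonlinearity then has a sign, up to a quadratic form whose kernel is $\ve^{-2}(F_a'F_{a*}'-F_aF_{a*})$. This kernel is of order one, and the form is controlled by finitely many moments of $F$; see \eqref{key}. Relative entropy is a classical tool in hydrodynamic limits \cite{Yau,SR}, and Tabary \cite{Tab} used it to compare two solutions of the Landau equation. Near a global Maxwellian it was combined with $L^\infty$ bounds in \cite{GuoB,DHWY}.

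The moments are supplied by Guo's double Duhamel argument \cite{Guo10}. We use two known ideas in it. A polynomial weight gains a factor $1/\fk$ at large velocities \cite{GMM,Cao}. Moreover, as observed by Guo, Jung and Zhou \cite{GJZ}, non-grazing trajectories reflect at most once within a few mean free times, so convexity is not needed. For a different use of polynomial tails around an Euler flow, in $\R^3$ with $\sqrt3<\kappa\le2$, see \cite{JSWZZ}.

The second point is the Knudsen layer. Curvature puts a velocity derivative on this layer, which is singular at grazing velocities. A parity argument shows that the layer starts only at order $\ve^4$. One flat layer, with one velocity derivative that is square integrable in the normal variable, is therefore enough, and no geometric correction is needed. The viscous layers follow the scheme of \cite{GHW}; see \cite{IS} for layers of this type on curved walls.

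Section \ref{S2} contains the estimates for the collision operator, and Section \ref{S3} constructs the Knudsen layer. In Section \ref{S4} we build $F_a$ and prove the main results.

\medskip
\noindent{\bf Notations.} We write $\jb v=(1+|v|^2)^{1/2}$, and $f_*,f',f_*'$ for the values of $f$ at $v_*,v',v_*'$. Constants $c,C>0$ never depend on $\ve$. The collision frequency of a Maxwellian $M$ is $\nu_M=\iint BM_*\,d\omega dv_*$, and $\nu=\nu_{\sM}$. For functions of $V$, we put $|f|_m=\sup\jb V^{-m}|f|$, and $|f|_\nu^2=(\nu f,f)$ defines the space $L^2_\nu$. We write $f=O_*(\ve^s)$ if $|f(t,x,v)|\le r(t,x)\jb v^m$, where $m$ depends only on $B$ and $\sup_t\|r(t)\|_{L^2\cap L^\infty(\Omega)}\le C\ve^s$.

\section{Some Estimates for the Collision Operators}\label{S2}

\subsection{Preliminaries}
In this subsection $w=\jb v^\fk\exp(\fa|v|^2)$ with $\fa,\fk\ge0$, and $\fk\ge\max\{10,2+64\pi\beta_0/\bar\beta\}$ if $\fa=0$. The Maxwellian $M=M_U$ ranges over a family with $U$ in a compact subset of $\{p>0,\,T>0\}$ and $wM\le C\exp(-c|v|^2)$. Uniformly in this family, $\nu_M\cong\jb v^\kappa$, and $\nu_M/|v|^\kappa\to\rho\bar\beta$ as $|v|\to\infty$. We shall use
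\begin{equation}\label{elem}
\begin{gathered}
\int|v-v_*|^\kappa\jb{v_*}^{-5}dv_*\le C\jb v^\kappa,\qquad
\max\{\jb v,\jb{v_*}\}\le\jb{v'}\jb{v_*'},\\
w(v)\le w(v')w(v_*')\exp(-\fa|v_*|^2).
\end{gathered}
\end{equation}

Let $Q_0$ be the gain operator with kernel $|v-v_*|^\kappa|\cos\theta|$, so that $Q_+\le\beta_0Q_0$ on nonnegative functions. Carleman's representation reads
\begin{equation}\label{carl}
Q_0(f,g)(v)=2\int_{\R^3}\frac{g(v')}{|v-v'|}\int_{\Sigma}\frac{f(v_*')}{|v'-v_*'|^{1-\kappa}}\,dv_*'\,dv',\qquad \Sigma=v+(v'-v)^\perp .
\end{equation}
The measure in \eqref{carl} is symmetric in $(v',v_*')$, so $Q_0(f,g)=Q_0(g,f)$. On the plane $\Sigma$ we have $|v'-v_*'|^2=|v-v'|^2+|v-v_*'|^2$ and $|v_*'|^2\ge|v|^2-|v'|^2$. Hence, for $\fk>2$ and $g\geq0$, the region $|v'|\le|v|/2$ contributes to $Q_0(\jb\cdot^{-\fk},g)$ at most
\begin{equation}\label{plane}
\frac{4\pi}{\fk-2}\int_{|v'|\le|v|/2}g(v')\,|v-v'|^{\kappa-2}\big(1+|v|^2-|v'|^2\big)^{1-\fk/2}dv'.
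\end{equation}

\begin{lemma}\label{bil}
We have $w|Q_\pm(f,g)|\le C\jb v^\kappa\|wf\|_{L^\infty}\|wg\|_{L^\infty}$.
\end{lemma}

\begin{proof}
For $Q_-$, and for $Q_+$ when $\fa>0$, use \eqref{elem}. Let $\fa=0$ and $f=g=w^{-1}$. If $|v|\le1$, or if $|v'|,|v_*'|\ge|v|/2$, then
\[
(\jb{v'}\jb{v_*'})^{-\fk}\le C\jb v^{-2(\fk-5)}\jb{v_*}^{-5}\le C\jb v^{-\fk}\jb{v_*}^{-5},
\]
and \eqref{elem} applies. By symmetry and \eqref{plane}, the remaining region contributes at most $C\jb v^{\kappa-\fk}$.
\end{proof}

Define a kernel $\sk_M\ge0$ by
\[
Q_+(M,f)+Q_+(f,M)+Q_-(f,M)=\int\sk_M(v,v_1)f(v_1)\,dv_1 .
\]
Put $\sk_{M,w}=\sk_M\,w(v)/w(v_1)$ and $E_R=\{|v|\le R,\ |v_1|\le R,\ |v-v_1|\ge1/R\}$.

\begin{lemma}\label{ker}
The following hold uniformly in $M$.
\begin{enumerate}
\item[(i)] $\sk_{M,w}\le C_R$ on $E_R$.
\item[(ii)] $\int\sk_{M,w}\mathbf 1_{E_R^c}\,dv_1\to0$ as $R\to\infty$, uniformly for $v$ in bounded sets.
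\item[(iii)] For $R$ large, $\int\sk_{M,w}\mathbf 1_{E_R^c}\,dv_1\le\frac14\nu_M(v)$ for all $v$.
\end{enumerate}
They also hold for $M=\sM$ and $w=\jb v^{-m}\sM^{-1}$ with $m\ge m_0$, where $m_0$ depends only on $B$.
\end{lemma}

\begin{proof}
In \eqref{carl} use $|v'-v_*'|^2\ge|v-v'||v-v_*'|$. Since $0\le(1-\kappa)/2<2$, this gives
\[
\sk_M(v,v_1)\le C|v-v_1|^{-(3-\kappa)/2}+C|v-v_1|^\kappa M(v).
\]
Both singularities are integrable and $w^{-1}\le C\jb v^{-5}$, so (i) and (ii) follow. For (iii) it now suffices to show that
\begin{equation}\label{limsup}
\limsup_{|v|\to\infty}\ \sup_M\ \nu_M^{-1}\int\sk_{M,w}\,dv_1\le\tfrac18 .
\end{equation}
The term $Q_-$ contributes $O(wM)$, which tends to zero.

For $w=\jb v^\fk\exp(\fa|v|^2)$, the gain terms are at most $2\beta_0wQ_0(w^{-1},M)$. By \eqref{elem}, the region $|v'|\ge|v|/2$ contributes $O(\exp(-c|v|^2))$. Consider the region $|v'|\le|v|/2$. If $\fa=0$, then \eqref{plane} and dominated convergence bound its contribution to \eqref{limsup} by $8\pi\beta_0/((\fk-2)\bar\beta)\le\frac18$. If $\fa>0$, use $w(v)M'/w_*'\le(wM)'\exp(-\fa|v_*|^2)$. As $v_*'$ runs over $\Sigma$, the velocity $v_*$ runs over a translate of $\Sigma$. Thus \eqref{carl} gives $O(|v|^{\kappa-2})=o(\nu_M)$.

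For $w=\jb v^{-m}\sM^{-1}$, the gain terms equal $\jb v^{-m}\iint B\sM_*(\jb{v'}^m+\jb{v_*'}^m)$. We have $|v'|\le|v_*|+|v-v_*||\sin\theta|$ and $|v_*'|\le|v_*|+|v-v_*||\cos\theta|$. So the left side of \eqref{limsup} is at most $\bar\beta^{-1}\int\beta(|\sin\theta|^m+|\cos\theta|^m)\,d\omega$, which tends to zero as $m\to\infty$.
\end{proof}

\subsection{Estimate for $\FL^{-1}$ and the resolvent}
Estimates for $\FL^{-1}$ with a small Gaussian loss are given in \cite{JLT0,OW}. The entropy method needs a loss that is only polynomial. Let $\cO$ be the space of smooth functions of $V$ each of whose derivatives has polynomial growth. Put
\[
\FL[N]f=\iint B\,N(V_*)(f+f_*-f'-f_*')\,d\omega dV_*,\qquad\text{so that }\FL=\FL[\sM].
\]
If $N$ has Gaussian decay, then $|\FL[N]f|_{m+1}\le C|f|_m$. By translation invariance, $\pa\FL[N]f=\FL[N]\pa f+\FL[\pa N]f$. In the same way $|\Gamma(f,g)|_{2m+1}\le C|f|_m|g|_m$, and $\Gamma$ maps $\cO\times\cO$ into $\cO\cap\cN^\perp$. The operators $\FL,\Gamma,\FP$ commute with the action of $O(3)$. We recall the coercivity estimate $(\FL f,f)\ge c|\IP f|_\nu^2$, see \cite{Guo03,GJJ}.

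Let $\FL_\xi=i\xi V_3+\FL$ for $\xi\in\R$, and let $s^\odd$ denote the part of $s$ that is odd in $V_3$. The functions
\[
A_1=V_1V_3,\qquad A_2=V_2V_3,\qquad A_3=V_3(|V|^2-5)
\]
belong to $\cN^\perp$. We write $\hat A_j=\FL^{-1}A_j$.

\begin{proposition}\label{res}
Let $s\in\cO\cap\cN^\perp$. The equation $\FL f=s$ has a unique solution $\FL^{-1}s\in\cO\cap\cN^\perp$. For $\xi\ne0$, the equation $\FL_\xi f=s$ has a unique solution $f\in\cO$. It satisfies $V_3f\in\cN^\perp$ and, for $m\ge m_0$,
\begin{equation}\label{resest}
|f|_{m+3}\le C_m\big(|s|_m+|\xi|^{-1}|s^\odd|_m\big),\qquad
|\nabla f|_{m+4}\le C_m\big(|\nabla s|_m+\jb\xi|f|_m\big).
\end{equation}
The constant $C_m$ does not depend on $\xi$.
\end{proposition}

\begin{proof}
{\it Step 1. Existence and an a priori bound.} Write $\FL=\nu-K$. The kernel of $K$ is bounded in modulus by $\tilde\sk=\sk_\sM(V,V_1)\sM(V_1)/\sM(V)$, and $\sM(V)\tilde\sk(V,V_1)$ is symmetric. Split $(\nu+i\xi V_3)^{-1}K=K^b+K^s$ by restricting the kernel to $E_R$ and to $E_R^c$. By Lemma \ref{ker}, we can fix $R$ so that
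\[
\int\tilde\sk\,\mathbf 1_{E_R^c}\jb{V_1}^{m+3}dV_1\le\tfrac14\nu\jb V^{m+3}.
\]
Thus $K^s$ has norm at most $\frac14$ for $|\cdot|_{m+3}$ and, by Schur's test, on $L^2_\nu$. The operator $K^b$ is compact on $L^2_\nu$, and $|K^bf|_{m+3}\le C|f|_\nu$.

Consequently $I-K^s-K^b$ is Fredholm of index zero on $L^2_\nu$. If $\FL_\xi f=0$, then $(\FL f,f)=0$, so $f\in\cN$ and $\xi V_3f=0$. For $\xi\neq0$ this gives unique solvability in $L^2_\nu$. For $\xi=0$, the operator $\nu^{-1}\FL$ is self-adjoint on $L^2_\nu$ with kernel $\cN$, so the equation is solvable when $s\perp\cN$.

Now let $f\in L^2_\nu$ solve $\FL_\xi f=s$ with $|s|_m<\infty$, without any orthogonality. The Neumann series of $K^s$ converges in both norms, so $|f|_{m+3}\le C(|s|_m+|f|_\nu)$. Also $c|\IP f|_\nu^2\le|(s,f)|\le C|s|_m|f|_\nu$. Therefore
\begin{equation}\label{apr}
|f|_{m+3}\le C\big(|s|_m+|\FP f|_\nu\big),\qquad\text{uniformly in }\xi\in\R .
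\end{equation}

{\it Step 2. Derivatives.} Let $|f|_m<\infty$. For $0<|h|\le1$ put $f_h=(f(\cdot+h)-f)/|h|$. Then
\[
\FL_\xi f_h=s_h-i\xi\frac{h_3}{|h|}f(\cdot+h)-\FL[\sM_h]f(\cdot+h).
\]
Moving the difference quotient onto the test functions gives $|\FP f_h|_\nu\le C|f|_m$. So \eqref{apr}, with $m+1$ in place of $m$, yields the second bound in \eqref{resest}, also for $\xi=0$. Next, $\FL_\xi\pa^\alpha f$ equals $\pa^\alpha s$ plus terms that contain only lower derivatives of $f$. The same argument and induction on $|\alpha|$ give $f\in\cO$.

{\it Step 3. The macroscopic part.} Let $\xi\ne0$ and $s\perp\cN$. Then $|\IP f|_\nu\le C|s|_m$, and $i\xi V_3f=s-\FL f\in\cN^\perp$. Write $\FP f=a+b\cdot V+c(|V|^2-5)$. The relations $(V_3f,1)=(V_3f,V_3)=0$ give $b_3=0$ and $|a|\le C|\IP f|_\nu$. The other three relations say that $(f,A_j)=0$. As in \cite{OW}, we test the equation with the functions $\hat A_j$, which are odd in $V_3$:
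\[
(b_1A_1+b_2A_2+cA_3,\hat A_j)=(i\xi)^{-1}(s^\odd,\hat A_j)-(V_3\IP f,\hat A_j).
\]
The matrix $((A_i,\hat A_j))_{i,j}$ is positive definite. This bounds $b_1,b_2,c$, and \eqref{apr} completes the proof.
\end{proof}

\section{A Steady Linear Boltzmann Equation on the Half-line}\label{S3}

The specular half-line problem is solved in \cite{GPS,OW,JLW}. On a curved wall we also need a velocity derivative, so we give a different construction. For $0<\lambda\le1$ and $\eta\ge0$ let
\[
\varpi_\lambda(\eta)=(\lambda+\eta)^{-1/4}(1+\eta)^{-1/2}.
\]
Note that $\|\varpi_\lambda\|_{L^2(\R_+)}\le C$ and $(1+\eta)^{-3/4}\le\varpi_\lambda\le\lambda^{-1/4}$.

\begin{theorem}\label{knud}
Let $b\in\cO$ be real and odd in $V_3$, with $V_3b\in\cN^\perp$. There are $m$ and $C$ with the following property. For each $\lambda\in(0,1]$ there is a real $\phi\in C^1([0,\infty)\times\R^3)$ such that $\phi(0,\cdot)-b$ is even in $V_3$ and
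\begin{equation}\label{kest}
\begin{gathered}
|\phi(\eta)|_m\le C(1+\eta)^{-3/4},\\
|\eta\pa_\eta\phi|_m+|\nabla_V\phi|_m+\lambda^{-1}|V_3\pa_\eta\phi+\FL\phi|_m\le C\varpi_\lambda(\eta).
\end{gathered}
\end{equation}
\end{theorem}

\begin{proof}
In this proof $f=O(\gamma)$ means $|f|_m\le C\gamma$ for some $m,C$ that depend only on $b$ and $B$.

{\it Step 1. Reduction to the line.} Since $\FL b\in\cO$ is odd in $V_3$, the function $b_1=-\FL b/V_3$ belongs to $\cO$. Put
\[
\phi_1=\Upsilon(\eta)(b+\eta b_1),\qquad S=-(V_3\pa_\eta+\FL)\phi_1 .
\]
Then $S(0,\cdot)=0$. Moreover $S(\eta,\cdot)\in\cN^\perp$, because $V_3b,V_3b_1\in\cN^\perp$. Extend $S$ by $S(-\eta,V)=S(\eta,JV)$, where $JV=(V_1,V_2,-V_3)$. The extension takes values in a finite-dimensional subspace of $\cO\cap\cN^\perp$. It is continuous, supported in $[-2,2]$, and smooth up to $\eta=0$ from each side. The same holds for $(\eta\pa_\eta)^jS$.

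Let $\hat S$ be the Fourier transform in $\eta$, and let $\Theta=\xi\pa_\xi$. Two integrations by parts give $\Theta^j\hat S=O(\jb\xi^{-2})$, and likewise for its $V$-derivatives. Since $\hat S$ is smooth and $\hat S(0)$ is even in $V_3$, we also have $(\Theta^j\hat S)^\odd=O(|\xi|)$.

{\it Step 2. Symbol estimates.} Call a family $s(\xi)\in\cO\cap\cN^\perp$, $\xi\ne0$, \emph{good} if
\[
s=O(\jb\xi^{-2}),\qquad s^\odd=O(|\xi|),\qquad\nabla_Vs=O(\jb\xi^{-1}).
\]
If $s$ is good and $f=\FL_\xi^{-1}s$, then \eqref{resest} gives $f=O(\jb\xi^{-2})$ and $\nabla_Vf=O(\jb\xi^{-1})$. The family $i\xi V_3f=s-\FL f$ is again good: the left side gives the second condition, and the right side gives the other two.

Take $f=\FL_\xi^{-1}\hat S$. We have
\[
f(\xi')-f(\xi)=\FL_{\xi'}^{-1}\big\{\hat S(\xi')-\hat S(\xi)-i(\xi'-\xi)V_3f(\xi)\big\},
\]
and the expression in braces lies in $\cN^\perp$. By repeated use of this identity and \eqref{resest}, $f$ and $\nabla_Vf$ are smooth in $\xi\ne0$, with
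\[
\FL_\xi\Theta f=\Theta\hat S-i\xi V_3f,\qquad
\FL_\xi\Theta^2f=\Theta^2\hat S-i\xi V_3f-2i\xi V_3\Theta f .
\]
The right sides are, in turn, good. Hence
\begin{equation}\label{symb}
\Theta^jf=O(\jb\xi^{-2}),\qquad\Theta^j\nabla_Vf=O(\jb\xi^{-1}),\qquad j=0,1,2 .
\end{equation}

{\it Step 3. Inversion.} Let $\varrho\in C_c^\infty(-1,1)$ be real and even with integral one, and let $\varrho_\lambda=\lambda^{-1}\varrho(\cdot/\lambda)$. Define
\[
\phi_2(\eta)=\frac1{2\pi}\int\exp(i\eta\xi)\,\hat\varrho(\lambda\xi)f(\xi)\,d\xi,\qquad\phi=\phi_1+\phi_2 .
\]
By uniqueness, $f(-\xi,V)=f(\xi,JV)=\overline{f(\xi,V)}$. So $\phi_2$ is real and $\phi_2(0)=\phi(0)-b$ is even in $V_3$. For $\eta\ge0$ we have $(V_3\pa_\eta+\FL)\phi=\varrho_\lambda*S-S$. This vanishes for $\eta\ge3$, and it is $O(\lambda)$ because $S$ is Lipschitz.

The functions $\phi_2$, $\nabla_V\phi_2$ and $\eta\pa_\eta\phi_2$ have Fourier transforms
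\[
\hat\varrho(\lambda\xi)f,\qquad\hat\varrho(\lambda\xi)\nabla_Vf,\qquad-(1+\Theta)\big(\hat\varrho(\lambda\xi)f\big).
\]
No mass appears at $\xi=0$ in the last one, since $\xi f\to0$ there. By \eqref{symb}, each of these three symbols $N$ satisfies $N,\Theta N=O(\jb\xi^{-1}\jb{\lambda\xi}^{-1})$. Its inverse transform is therefore $O(\log(2/\lambda))$. Splitting the integral at $|\xi|=1/\eta$, and integrating by parts once in the outer region, shows that it is also
\[
O\Big(\int_{|\xi|\le1/\eta}\frac{d\xi}{\jb\xi}+\frac1{\eta\jb{1/\eta}}+\frac1\eta\int_{|\xi|\ge1/\eta}\frac{d\xi}{|\xi|\jb\xi}\Big)
=O\Big(\frac{1+|\log\eta|}{1+\eta}\Big).
\]
Using the first bound for $\eta\le\lambda$ and the second for $\eta\ge\lambda$ gives $O(\varpi_\lambda)$. Finally $\phi_2=O(1)$, because $f$ is integrable in $\xi$. This proves \eqref{kest}.
\end{proof}

\section{Hilbert Expansion in General Domains}\label{S4}

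\subsection{Linear parts of the expansion}
A \emph{monomial of order $j\ge1$} is an expression $c(U)\pa^{\alpha_1}U\cdots\pa^{\alpha_r}U$ in the components of $U$, where $c$ is smooth, $\pa=\pa_{t,x}$, $|\alpha_i|\ge1$ and $\sum|\alpha_i|=j$. The quantities $\cD V$ and $\cD\log M_U$ are polynomials in $V$ whose coefficients are sums of monomials of order one. By Proposition \ref{res} and induction,
\begin{equation}\label{struct}
g_j=\sum_{\text{finite}}(\text{monomial of order }j)\times(\text{element of }\cV),\qquad1\le j\le5 .
\end{equation}
Here $\cV\subset\cO\cap\cN^\perp$ is a finite-dimensional $O(3)$-invariant space that depends only on $B$. Indeed, such spaces are mapped into finite-dimensional invariant spaces by multiplication with polynomials of bounded degree, by $\nabla_V$, by $\Gamma$ and by $\FL^{-1}\IP$. In particular,
\begin{equation}\label{g1}
g_1=-\varsigma^{-1}\FL^{-1}\Big\{\big(V\otimes V-\tfrac13|V|^2I\big):\nabla u+\tfrac12(|V|^2-5)V\cdot\frac{\nabla T}{\sqrt T}\Big\}.
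\end{equation}
By isotropy, the contributions of $\ve^2g_1$ to $\Pi$ and $q$ are
\[
-\ve^2\lambda_1(T)\big(\nabla u+\nabla u^t-\tfrac23\dv u\,I\big)\quad\text{and}\quad-\ve^2\lambda_2(T)\nabla T,
\]
where $\lambda_1,\lambda_2$ are positive multiples of $T^{1-\kappa/2}$.

For $\bar f\in\cS$ we have $\nabla[\bar f]=\ve^{-1}e[\pa_y\bar f]+(Dz)^t[\nabla_z\bar f]+O(\ve^\infty)$. A smooth function of $x$ that multiplies $[\bar f]$ can be expanded by Taylor's formula in $d=\ve y$. So every monomial, evaluated at \eqref{Ueps}, has an expansion $\sum_i\ve^i(f_i+[\bar f_i])$ with \emph{interior coefficients} $f_i\in H^\infty$ and \emph{layer coefficients} $\bar f_i\in\cS$. The error after the power $\ve^N$ is $O_*(\ve^{N+1})$. The trace of the error is $O(\ve^{N+1})$ in every $H^s((0,\tau)\times\pa\Omega)$, and all bounds on the wall below are meant in these norms. Also,
\begin{equation}\label{size}
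\text{a monomial of order $j$, evaluated at $U^\ve$, is }O_*(\ve^{1-j}),
\end{equation}
and its trace is $O(\ve^{1-j})$.

\begin{proposition}\label{prof}
Admissible profiles exist. For any admissible profiles, $\bar u_1^\perp=0$ and $\cE[U^\ve]=O_*(\ve^5)$. On the wall, $u^\ve\cdot e=0$, and $(\Pi e)^\parallel$ and $q\cdot e$ are $O(\ve^7)$.
\end{proposition}

\begin{proof}
{\it Step 1. The linear problems.} We record the first power of $\ve$ at which $\bar U_i$ can occur. Since $u_0\cdot e=0$ on the wall, inside the layer
\[
u^\ve\cdot e=\ve\big(\gamma y+u_1\cdot e|_{\pa\Omega}+\bar u_1^\perp\big)+O(\ve^2),\qquad\gamma=e\cdot\nabla(u_0\cdot e)|_{\pa\Omega}.
\]
Hence the coefficient of $\ve^i$ in $D_tU^\ve$ involves only profiles of index at most $i$. By \eqref{struct}, $\bar U_i$ enters $\ve^{2j}g_j$ at powers $\ge i+j$, and enters its first derivatives at powers $\ge i+j-1$. In \eqref{fluid}, therefore, $\bar U_i$ occurs at the power $\ve^{i-1}$ only through $\pa_y\bar u_i^\perp$ in $\dv u$ and $e\,\pa_y\bar p_i$ in $\nabla p$.

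Setting the layer coefficients of $\ve^{i-1}$ in $\cE_u^\perp$ and $\cE_p$ to zero gives
\begin{equation}\label{P1}
\pa_y(\bar p_i,\bar u_i^\perp)=\mathfrak f_i .
\end{equation}
Setting the interior coefficient of $\ve^i$ in $\cE$ to zero, and imposing $u^\ve\cdot e=0$ on the wall, gives
\begin{equation}\label{P2}
\mathcal AU_i=\mathfrak g_i,\qquad u_i\cdot e|_{\pa\Omega}=-\bar u_i^\perp|_{y=0},
\end{equation}
where $\mathcal A$ is the Euler operator linearized at $U_0$. The sources $\mathfrak f_i\in\cS$ and $\mathfrak g_i\in H^\infty$ depend only on profiles of index less than $i$, and they vanish for $i=1$. Thus $\bar p_1=\bar u_1^\perp=0$ and $u_1\cdot e|_{\pa\Omega}=0$.

Finally, set to zero the layer coefficients of $\ve^i$ in $\cE_u^\parallel$ and $\cE_T$, and the coefficients of $\ve^{i+1}$ in the traces of $(\Pi e)^\parallel$ and $q\cdot e$. For $W_i=(\bar u_i^\parallel,\bar T_i)$ this gives
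\begin{equation}\label{P3}
\big(\pa_t+u_0\cdot\nabla_z+\gamma y\pa_y+\mathcal B-\Lambda\pa_y^2\big)W_i=\mathfrak h_i,\qquad\pa_yW_i|_{y=0}=\mathfrak b_i .
\end{equation}
Here $\nabla_z$ is the covariant derivative on $\pa\Omega$ and $\Lambda=\rho_0^{-1}\mathrm{diag}(\lambda_1,\lambda_1,\frac25\lambda_2)$. The coefficients, including the matrix $\mathcal B$, are functions of $(t,z)$ determined by $U_0$. The datum $\mathfrak b_i\in H^\infty$ depends on profiles of index less than $i$. The source $\mathfrak h_i\in\cS$ depends on these and on $U_i,\bar p_i,\bar u_i^\perp$. For example,
\begin{equation}\label{b1}
\mathfrak b_1=-\big(((\nabla u_0+\nabla u_0^t)e)^\parallel,\ e\cdot\nabla T_0\big).
\end{equation}
If \eqref{P1}--\eqref{P3} hold for $1\le i\le5$, then all coefficients of $\cE[U^\ve]$ up to $\ve^4$ vanish, and so do those of the two traces up to $\ve^6$. This gives the stated bounds.

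{\it Step 2. Existence.} We solve \eqref{P1}, \eqref{P2}, \eqref{P3} in this order for $i=1,\dots,5$. Problem \eqref{P1} is solved by integrating from $y=\infty$. For the other two, extend $U_0$ smoothly to some interval $[-\tau_0,\tau]$, keeping \eqref{euler}. The extension need not solve the Euler equations. Extend the sources and boundary data so that they vanish near $t=-\tau_0$, and look for solutions that vanish there. All compatibility conditions then hold.

In \eqref{P2}, subtract a lifting of the boundary datum and use the unknowns $(p_i,u_i,\frac52T_i/T_0-p_i/p_0)$. The system becomes symmetric hyperbolic, its boundary matrix has constant rank two, and the condition $u_i\cdot e=0$ is maximal nonnegative. For such a problem, with smooth coefficients and an $H^\infty$ source that vanishes in the past, there is an $H^\infty$ solution that vanishes in the past \cite{Gues,Sec}. (These papers use anisotropic spaces $H^s_*$, and $H_*^{2s}\subset H^s$. Unbounded domains with compact boundary follow by finite speed of propagation.)

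In \eqref{P3}, subtract $y\Upsilon(y)\mathfrak b_i$. Follow the flow of the tangent field $u_0$ on $\pa\Omega$, use frames that are parallel along it, and replace $y$ by $y\exp(-\int\gamma\,dt)$. We obtain
\[
\pa_tW+\tilde{\mathcal B}W-\tilde\Lambda\pa_y^2W=\tilde{\mathfrak h},\qquad\pa_yW|_{y=0}=0 .
\]
This is a uniformly parabolic system on the half-line, with $\tilde\Lambda$ diagonal and with $z$ as a parameter. Its variational solution satisfies $W,\pa_tW,\pa_y^2W\in L^2$. Derivatives in $(t,z)$, and their products with powers of $\jb y$, solve problems of the same form, with sources that are in $L^2$ by induction. Higher $y$-derivatives are read off from the equation. Hence $W_i\in\cS$.
\end{proof}

From now on $U=U^\ve$ and $M=M_{U^\ve}$, with admissible profiles and $\ve$ small. By \eqref{weight}, $wM\le C\exp(-c|v|^2)$.

\begin{proposition}\label{approx}
There is a Knudsen layer $\hat g$ such that the function $F_a$ in \eqref{Fa} is $C^1$ and satisfies \eqref{BC} and \eqref{hilb}. Moreover, with $\cR=\cD F_a-\ve^{-2}Q(F_a,F_a)$,
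\begin{equation}\label{Faest}
|F_a-M|\le\min\{\tfrac12,C\ve^2\jb v^{m_1}\}M,\qquad|\cR|\le r(t,x)\jb v^{m_1}M .
\end{equation}
Here $m_1$ depends only on $B$, $\sup_t\|r\|_{L^2}\le C\ve^5$, and $\sup_t\|r\|_{L^\infty}\le C$.
\end{proposition}

\begin{proof}
{\it Step 1. The fluid part.} By \eqref{CE}, the residual of $M(1+g)$, divided by $M$, is
\[
\FP\cD_U(1+g)+\ve^{10}\IP\cD_Ug_5-\varsigma\sum_{i,j\le5,\ i+j\ge6}\ve^{2(i+j-1)}\Gamma(g_i,g_j).
\]
The first term is a quadratic polynomial in $V$ with coefficients bounded by $C|\cE[U^\ve]|$. So Proposition \ref{prof}, \eqref{struct} and \eqref{size} show that the whole expression is $O_*(\ve^5)$. They also give $g=O_*(\ve^2)$ and $\cD g=O_*(\ve)$.

{\it Step 2. The error on the wall.} On the wall $u^\ve\cdot e=0$. So $M$ satisfies \eqref{BC}, and the reflection acts on $V$ by changing the sign of $V\cdot e$. In this step, parity refers to this reflection.

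For $j\ge3$ we have $\ve^{2j}g_j=O(\ve^4)$. By \eqref{g1} and $\bar u_1^\perp=0$, the trace of $\cD_Ug_1$ equals
\[
-\frac1{\ve\varsigma}(V\cdot e)\,\FL^{-1}\Big\{(V\cdot e)\Big(\sqrt T\,V\cdot\pa_y^2\bar u_1^\parallel+\tfrac12(|V|^2-5)\pa_y^2\bar T_1\Big)\Big\}+O(1).
\]
The singular term is a product of two odd functions, so it is even. Hence $g_2^\odd=O(1)$, and
\begin{equation}\label{odd}
g^\odd=\ve^2g_1^\odd+O(\ve^4).
\end{equation}

Choose a finite partition of unity $\{\vartheta_\alpha\}$ on $\pa\Omega$, and smooth rotations $O_\alpha(z)$ near $\operatorname{supp}\vartheta_\alpha$ with $O_\alpha e=(0,0,1)$. One chart suffices in the half-space. The matrix $((A_i,\hat A_j))$ is invertible, so the elements of $\cV$ that are odd in $V_3$ form a direct sum
\[
\mathcal W\oplus\mathrm{span}\{\hat A_1,\hat A_2,\hat A_3\},\qquad\mathcal W=\{b\in\cV:\ b\text{ odd in }V_3,\ b\perp A_1,A_2,A_3\}.
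\]
Let $\{b_l\}$ be a basis of $\mathcal W$, and write
\[
\vartheta_\alpha g^\odd=\sum_lc_{\alpha l}(t,z)\,b_l(O_\alpha V)+\sum_{j=1}^3c'_{\alpha j}(t,z)\,\hat A_j(O_\alpha V).
\]
By \eqref{g1}, $g_1^\odd$ has no component in $\mathcal W$. So \eqref{odd} gives $c_{\alpha l}=O(\ve^4)$. The $c'_{\alpha j}$ are determined by the products $(g,A_j(O_\alpha\cdot))$, which are multiples of the components of $(\Pi e)^\parallel$ and of $q\cdot e$. Hence $c'_{\alpha j}=O(\ve^7)$.

{\it Step 3. The Knudsen layer.} Each $b_l$ satisfies $V_3b_l\in\cN^\perp$, because it is odd and orthogonal to $V_3,A_1,A_2,A_3$. Let $\phi_l$ be given by Theorem \ref{knud} with $b=b_l$ and $\lambda=\ve^2$. Let $\sigma(t,z)$ be the trace of $\varsigma/\sqrt T$, and put $\eta=\sigma d/\ve^2$. Define
\begin{equation}\label{ghat}
\hat g=-\Upsilon(d/d_0)\sum_\alpha\Big\{\sum_lc_{\alpha l}\,\phi_l(\eta,O_\alpha V)+\Upsilon(\eta)\sum_jc'_{\alpha j}\,\hat A_j(O_\alpha V)\Big\},
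\end{equation}
where functions on the wall are evaluated at $z(x)$. Then $g+\hat g$ is even on the wall, so $F_a$ satisfies \eqref{BC}.

The function $\ve^2\Upsilon(\eta)\hat A_j$ also satisfies \eqref{kest}. So $\hat g$ is a finite sum of terms $\Upsilon(d/d_0)\,c\,\phi(\eta,OV)$, with $c=O(\ve^4)$ and $\phi$ satisfying \eqref{kest}. Since $\nabla U^\ve$ is bounded, $|u^\ve\cdot e|+|\sigma\sqrt T-\varsigma|\le Cd$. Therefore
\[
\cD\eta=\ve^{-2}\varsigma\,(OV)_3+O(\eta\jb v),\qquad|\cD(OV)|+|\cD\log M|\le C\jb v^3 .
\]
The curvature enters only through the bounded terms. The chain rule and \eqref{kest} now give
\[
|\hat g|+|\cD_U\hat g+\ve^{-2}\varsigma\FL\hat g|\le C\hat r\jb v^m,\qquad
\hat r=\mathbf 1_{d\le2d_0}\,\varpi_{\ve^2}(\eta)\sum\big(|c|+|\nabla_{t,z}c|\big),
\]
where $m$ depends only on $B$. We have $\|\hat r\|_{L^2}\le C\ve^5$ and $\|\hat r\|_{L^\infty}\le C\ve^{7/2}$. The first bound in \eqref{kest} gives $\hat g=O_*(\ve^4)$, and then $\cD\hat g=O_*(\ve^2)$. The other new terms in the residual of $M(1+g+\hat g)$, divided by $M$, are
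\[
-\ve^{-2}\varsigma\{\Gamma(g,\hat g)+\Gamma(\hat g,g)+\Gamma(\hat g,\hat g)\}.
\]
After increasing $m$, they too are bounded by $C\hat r\jb v^m$.

{\it Step 4. Positivity.} Let $\tilde g=g+\hat g$. We have $|\Xi(s)-s|\le Cs^4$ and $|\Xi'(s)-1|\le C|s|^3$. So $\Xi(\tilde g)-\tilde g=O_*(\ve^8)$ and $\cD(\Xi(\tilde g)-\tilde g)=O_*(\ve^7)$. Replacing $\tilde g$ by $\Xi(\tilde g)$ thus changes the residual by $O_*(\ve^6)M$, which proves \eqref{Faest}.

Finally, let $F_i,\bar F_i$ be the interior and layer coefficients of $M(1+g)$ at fixed $v$. By Taylor's formula and \eqref{weight}, the error after $\ve^4$, multiplied by $w$, is $O(\ve^5)$ in $L^2\cap L^\infty$. Since $F_a-M(1+g)=M(\hat g+O_*(\ve^8))$, we obtain \eqref{hilb}.
\end{proof}

We can now fix
\begin{equation}\label{k0}
\fk_0=\max\{10,\ 2+64\pi\beta_0/\bar\beta,\ 2m_1+6\}.
\end{equation}
In both cases of \eqref{weight}, $w\ge c\jb v^{\fk_0}$.

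\subsection{Estimates on the remainder}
Write $G=F-F_a$ and $H(t)=H(F(t)|F_a(t))$. The constants below do not depend on $t_1\in(0,\tau]$.

\begin{lemma}\label{ent}
Let $F\ge0$ be a solution on $[0,t_1]$ with $\sup_t\|wG\|_{L^\infty}\le1$. Then, for $t\le t_1$,
\[
c\|w^{1/2}G(t)\|_{L^2}^2\le H(t)\le C\big(H(0)+\ve^{10}\big).
\]
\end{lemma}

\begin{proof}
We have $F+F_a\le Cw^{-1}$, $|\log F_a|\le C\jb v^2$ and $(\sqrt F-\sqrt{F_a})^2\le\sh$. Hence
\begin{equation}\label{hb}
wG^2\le C\sh,\qquad\sh\le C\jb v^2w^{-1}.
\end{equation}
The first inequality gives the lower bound.

{\it Step 1. The entropy identity.} Put $\varphi=F/F_a$ and $\psi=\varphi-1$. Let $\zeta=\exp(-\lambda\jb{x'})$, where $x'$ denotes the non-periodic coordinates and $0<\lambda\le1$. Let $H_\zeta=\iint\zeta\sh$. We claim that
\begin{equation}\label{id}
H_\zeta(t)-H_\zeta(0)=\int_0^t\!\!\iint\Big\{\sh\,\cD\zeta-\zeta\psi\cR+\frac\zeta{\ve^2}\big(Q(F,F)\log\varphi-Q(F_a,F_a)\psi\big)\Big\}.
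\end{equation}
Let $\Psi(s)=s\log s-s+1$ and $0<\iota\le1$. Both $F$ and $F_a$ are absolutely continuous along almost every trajectory, and there
\[
\cD\{F_a\Psi(\varphi+\iota)\}=\log(\varphi+\iota)\,\cD F+\{\iota\log(\varphi+\iota)-\iota-\psi\}\cD F_a .
\]
By \eqref{Faest}, $|\cD F_a|\le C\ve^{-2}\jb v^{m_1+1}F_a$. With Lemma \ref{bil}, this shows that all terms are integrable against $\zeta$. Multiply by $\zeta$, integrate using the invariance of Lebesgue measure, and let $\iota\downarrow0$. The term $Q_+(F,F)\log(\varphi+\iota)$ converges monotonically. All others converge by dominated convergence, since $F|\log(\varphi+\iota)|\le F|\log\varphi|+F$. This proves \eqref{id}. It also shows that $\zeta Q_\pm(F,F)\log\varphi$ are integrable.

{\it Step 2. The collision terms.} Fix $(t,x)$ outside a null set. We use the weak form of $Q$, the inequality $s\log(s'/s)\le s'-s$, and the identity $\varphi\varphi_*=1+\psi+\psi_*+\psi\psi_*$. They give
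\begin{align}
&\int\big(Q(F,F)\log\varphi-Q(F_a,F_a)\psi\big)\,dv\nonumber\\
&\quad=\frac12\iiint BF_aF_{a*}\Big\{\varphi\varphi_*\log\frac{\varphi'\varphi_*'}{\varphi\varphi_*}-(\psi'+\psi_*'-\psi-\psi_*)\Big\}\nonumber\\
&\quad\le\frac12\iiint BF_aF_{a*}(\psi'\psi_*'-\psi\psi_*)
=\frac12\iiint B\,(F_a'F_{a*}'-F_aF_{a*})\,\psi\psi_* .\label{key}
\end{align}
Since $M'M_*'=MM_*$, estimate \eqref{Faest} implies that $F_a'F_{a*}'\cong F_aF_{a*}$, which justifies the last change of variables. It also implies
\[
|F_a'F_{a*}'-F_aF_{a*}|\le C\ve^2\jb v^{m_1}\jb{v_*}^{m_1}F_aF_{a*}.
\]
As $F_a\psi=G$, the right side of \eqref{key} is at most
\[
C\ve^2\iint|v-v_*|^\kappa\jb v^{m_1}\jb{v_*}^{m_1}|G||G_*|\,dv_*dv
\le C\ve^2\int\jb v^{2m_1+6}G^2dv\le C\ve^2\int\sh\,dv .
\]
Here we used Young's inequality for $|v-v_*|\le1$, the Cauchy--Schwarz inequality for $|v-v_*|\ge1$, and \eqref{hb}.

{\it Step 3. Conclusion.} In the same way,
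\[
\int|\psi\cR|\,dv\le2r\int\jb v^{m_1}|G|\,dv\le r^2+C\int\sh\,dv .
\]
Moreover $|\cD\zeta|\le\lambda|v|\zeta\le(1+\lambda^4|v|^4)\zeta$, while $\int|v|^4\sh\,dv\le C$ and $\int\zeta\,dx\le C\lambda^{-3}$. So \eqref{id} gives
\[
H_\zeta(t)\le H(0)+C\int_0^tH_\zeta\,ds+C(\ve^{10}+\lambda).
\]
Apply Gronwall's inequality and let $\lambda\downarrow0$.
\end{proof}

We turn to the $L^\infty$ estimate. The next lemma is a form of the single-bounce idea of \cite{GJZ}. Let $X_s(x,v)$ be the position component of $\Phi_{-s}(x,v)$.

\begin{lemma}\label{geo}
For $R\ge1$ and $\vartheta>0$ there is $s_0>0$ with the following property. For $0<s\le s_0$, almost every $x\in\Omega$, and every bounded Borel function $A\ge0$ on $\Omega$,
\[
\int_{|v|\le R}A(X_s(x,v))\,dv\le\vartheta\sup A+C_Rs^{-3/2}\|A\|_{L^2(\Omega)} .
\]
\end{lemma}

\begin{proof}
For the velocities with $X_s=x-sv$, change variables and use the Cauchy--Schwarz inequality. This covers all velocities if $d(x)>Rs$. So let $d(x)\le Rs$ and put $e_0=e(x)$. Choose $\lambda\in(0,1]$ so that $\{|v|\le R,\ |v\cdot e_0|<\lambda\}$ has measure at most $\vartheta$. This set gives the term $\vartheta\sup A$.

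Below, the constants in $O(s)$ depend only on $R,\lambda,\Omega$. Within distance $2R^2s/\lambda$ of $x$ we have $e=e_0+O(s)$. If $v\cdot e_0\le-\lambda$, then $d$ increases along the backward trajectory, and there is no reflection. It remains to treat the convex set $\mathcal C=\{|v|\le R,\ v\cdot e_0\ge\lambda\}$. For $v\in\mathcal C$ and $0\le\ell\le2R/\lambda$,
\[
s^{-1}d(x-s\ell v)=d(x)/s-\ell\,v\cdot e_0+O(s)\quad\text{in }C^1_{\ell,v}.
\]
So the left side has a unique zero $\ell(v)$, and in $C^1(\mathcal C)$,
\[
\ell(v)=\frac{d(x)}{s\,v\cdot e_0}+O(s),\qquad e_b(v):=e(x-s\ell(v)v)=e_0+O(s).
\]
If $\ell(v)\ge1$, then $X_s=x-sv$. If $\ell(v)<1$, then $d$ increases after the first reflection, so there is no second one. In that case
\[
\frac{X_s-x}s=-v+2(1-\ell)(v\cdot e_b)e_b=-v+2(v\cdot e_0)e_0-\frac{2d(x)}se_0+O(s).
\]
The middle expression is defined on all of $\mathcal C$, and it is $O(s)$-close in $C^1$ to an isometry. Since $\mathcal C$ is convex, for small $s$ this map is injective, with Jacobian at least $\frac12$ in modulus. A change of variables completes the proof.
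\end{proof}

To obtain nonnegative solutions, we use $\tilde Q(F)=Q_+(|F|,|F|)-Q_-(F,F)$, which equals $Q(F,F)$ when $F\ge0$. Put
\[
\mathscr N(G)=\tilde Q(F_a+G)-\tilde Q(F_a)+\nu_MG,\qquad h=wG .
\]
The equation $\cD F=\ve^{-2}\tilde Q(F)$ with \eqref{BC} is equivalent to
\begin{equation}\label{duh}
\begin{aligned}
h(t,x,v)={}&\exp(-I(t_0))\,h\big(t_0,\Phi_{t_0-t}(x,v)\big)\\
&+\int_{t_0}^t\exp(-I(s))\,w\big\{\ve^{-2}\mathscr N(G)-\cR\big\}\big(s,\Phi_{s-t}(x,v)\big)\,ds,
\end{aligned}
\end{equation}
where $I(s)=\ve^{-2}\int_s^t\nu_M(s',\Phi_{s'-t}(x,v))\,ds'$. Note that
\begin{equation}\label{one}
\int_{t_0}^t\ve^{-2}\nu_M\exp(-I(s))\,ds\le1,\qquad w|\cR|\le C\nu_M .
\end{equation}

Let $F_{(j)}=F_a+G_j$ and $h_j=wG_j$ with $\|h_j\|_{L^\infty}\le\delta_1$, $j=1,2$. Let $\ve$ be so small that $\|w(F_a-M)\|_{L^\infty}\le\delta_1$. With $\Delta=|G_1-G_2|$, the quantity $|\mathscr N(G_1)-\mathscr N(G_2)|$ is at most
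\[
Q_+(|F_{(1)}|,\Delta)+Q_+(\Delta,|F_{(2)}|)+Q_-(\Delta,|F_{(2)}|)+Q_-(|F_{(1)}-M|,\Delta).
\]
Since $|F_{(j)}-M|\le2\delta_1w^{-1}$, Lemma \ref{bil} gives
\begin{equation}\label{lip}
w|\mathscr N(G_1)-\mathscr N(G_2)|\le\int\sk_{M,w}(v,v_1)|h_1-h_2|(v_1)\,dv_1+C\delta_1\nu_M\|h_1-h_2\|_{L^\infty}.
\end{equation}
Also $\mathscr N(0)=0$.

\begin{lemma}\label{linf}
For every sufficiently small $\delta_1\in(0,1]$ and all small $\ve$ the following holds. If $h$ solves \eqref{duh} on $[0,t_1]$ and $h^*:=\sup_{t\le t_1}\|h(t)\|_{L^\infty}\le\delta_1$, then
\[
h^*\le C\Big(\|h(0)\|_{L^\infty}+\ve^2+\ve^{-3}\sup_{t\le t_1}\|G(t)\|_{L^2}\Big).
\]
\end{lemma}

\begin{proof}
Put $Y=\|h(0)\|_{L^\infty}+C\ve^2+C\delta_1h^*$ and $A_R(t,x)=\int_{|v|\le R}|h|\,dv$. Fix $R$ as in Lemma \ref{ker}(iii). By \eqref{duh}--\eqref{lip} and Lemma \ref{ker}(i),
\begin{equation}\label{first}
h^*\le Y+\tfrac14h^*+C_R\sup_t\|A_R(t)\|_{L^\infty}.
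\end{equation}
Let $\vartheta>0$. By Lemma \ref{ker}(ii), there is $R'$ such that $\int\sk_{M,w}\mathbf 1_{E_{R'}^c}dv_1\le\vartheta\nu_M$ for $|v|\le R$. Trajectories preserve $|v|$, so \eqref{duh} gives, for $|v|\le R$,
\[
|h(t,x,v)|\le Y+\vartheta h^*+\frac{C_{R'}}{\ve^2}\int_0^t\exp\Big(-\frac{c_Rs}{\ve^2}\Big)A_{R'}\big(t-s,X_s(x,v)\big)\,ds .
\]
Choose $L$, independent of $\ve$, so large that the times with $s/\ve^2\notin[L^{-1},L]$ contribute at most $\vartheta h^*$. Integrate over $|v|\le R$. For the remaining times apply Lemma \ref{geo}, with its parameter small in terms of $\vartheta$, $R$ and $R'$. This is allowed once $L\ve^2\le s_0$. We obtain
\[
A_R(t,x)\le C_R(Y+3\vartheta h^*)+C_\vartheta\,\ve^{-3}\sup_t\|G(t)\|_{L^2}.
\]
The constant $C_R$ does not depend on $\vartheta$ or $\delta_1$. Insert this bound into \eqref{first}, and take $\vartheta$ and $\delta_1$ small.
\end{proof}

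\subsection{Proof of Theorem \ref{main}}
Propositions \ref{prof} and \ref{approx} give the profiles and \eqref{hilb}. It remains to construct $F^\ve$.

Suppose that $F(t_0)\ge0$ and $\|h(t_0)\|_{L^\infty}\le\delta_1/4$. Consider the right side of \eqref{duh} as a map on the ball $\sup_t\|h\|_{L^\infty}\le\delta_1$, over the interval $[t_0,\min\{t_0+c_1\ve^2,\tau\}]$. By \eqref{one}, \eqref{lip} and Lemma \ref{ker}, its Lipschitz constant is at most $\frac14+C\delta_1+C_Rc_1$. We fix $\delta_1$ and $c_1$ so that this is at most $\frac12$ and Lemma \ref{linf} applies. The image of $0$ has norm at most $\delta_1/4+C\ve^2\le\delta_1/2$. So the map has a unique fixed point in the ball.

Along almost every trajectory, the resulting $F$ satisfies
\[
\cD F\ge-\ve^{-2}F\iint BF_*\,d\omega dv_*,
\]
and the integral is bounded along that trajectory. Hence $F\ge0$, and $F$ solves \eqref{BE}--\eqref{BC}.

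Start at $t_0=0$ with $\delta_0\le\delta_1/4$. On any interval $[0,t_1]$ reached by this construction, Lemmas \ref{ent} and \ref{linf} give \eqref{est}, with a constant independent of $t_1$. In particular, by \eqref{data},
\[
\|h(t_1)\|_{L^\infty}\le C(\delta_0+\ve^2)\le\delta_1/4
\]
if $\delta_0$ and $\ve_0$ are small. The construction can therefore be repeated, and it reaches $\tau$ in finitely many steps. Uniqueness follows from the same contraction estimate on successive intervals. \qed

\subsection{Proof of Corollary \ref{cor}}
We first check that $\mathcal Z(0)\le C\ve^5$. Where $|\log(M/\mu)|\le1$ we have $\sh\le G^2/F_a\le CG^2/\mu$. Elsewhere, \eqref{hb} gives $\sh\le C\jb v^2w^{-1}|\log(M/\mu)|^{10}$. Since $\log(M/\mu)=O_*(\ve)$ and $w^{-1}$ is Gaussian, we get $H(0)\le C\ve^{10}$. So Theorem \ref{main} applies for small $\ve$, and $\|wG\|_{L^\infty}\le C\ve^2$ on $[0,\tau]$.

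We now use the energy estimate of \cite{GJJ}. Put
\[
f=\frac G{\sqrt\mu},\qquad f_a=\frac{F_a-\mu}{\sqrt\mu}+\frac f2,\qquad
\Gamma_\mu(f_1,f_2)=\frac{Q(\sqrt\mu f_1,\sqrt\mu f_2)}{\sqrt\mu},
\]
and let $L_\mu f=-\Gamma_\mu(\sqrt\mu,f)-\Gamma_\mu(f,\sqrt\mu)$. Then
\begin{equation}\label{feq}
\cD f+\ve^{-2}L_\mu f=-\tfrac12f\,\cD\log\mu+\ve^{-2}\{\Gamma_\mu(f_a,f)+\Gamma_\mu(f,f_a)\}-\cR/\sqrt\mu .
\end{equation}
By \eqref{temp}, $w\sqrt\mu\ge c\exp(c|v|^2)$. Hence
\[
|f|\le C\ve^2\exp(-c|v|^2),\qquad|f_a|\le C\ve\exp(-c|v|^2),\qquad\|\cR/\sqrt\mu\|_{L^2}\le C\ve^5 .
\]
Let $\|\cdot\|$ and $\|\cdot\|_\nu$ be the norms of $L^2(\zeta\,dvdx)$ and $L^2(\nu_\mu\zeta\,dvdx)$, with $\zeta$ as in Lemma \ref{ent}. Let $f^\perp$ be the part of $f$ orthogonal to $\ker L_\mu$. Multiply \eqref{feq} by $\zeta f$ and integrate. There is no boundary term, because $\mu$ satisfies \eqref{BC}.

The Cauchy--Schwarz inequality gives
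\[
\Big|\int\Gamma_\mu(f_1,f_2)f_3\,dv\Big|^2\le C\int\nu_\mu f_3^2\,dv\iint|v-v_*|^\kappa f_{1*}^2f_2^2\,dv_*dv .
\]
So the $\Gamma_\mu$ terms contribute at most $C\ve^{-1}(\|f\|+\|f^\perp\|_\nu)\|f^\perp\|_\nu$.

Next, $|\cD\log\mu|\le C|\nabla_{t,x}U_0|\jb v^3$. The region $|v|\le\ve^{-1/4}$ contributes at most $C\|f\|^2+C\ve^{-3/2}\|f^\perp\|_\nu^2$. By the Gaussian bound on $f$, its complement contributes at most $C\ve^5\|f\|$. The term containing $\cD\zeta$ is at most $\|f\|^2+C\lambda$, as in Lemma \ref{ent}.

The dissipation $c\ve^{-2}\|f^\perp\|_\nu^2$ absorbs all terms containing $f^\perp$, and we are left with
\[
\frac d{dt}\|f\|^2\le C\big(\|f\|^2+\ve^{10}+\lambda\big).
\]
Gronwall's inequality and $\lambda\downarrow0$ give $\sup_t\|G/\sqrt\mu\|_{L^2}\le C\ve^5$. \qed

\end{document}
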